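\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{tm}{Theorem}[section]
\newtheorem{pr}[tm]{Proposition}
\newtheorem{lem}[tm]{Lemma}
\newtheorem{cor}[tm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[tm]{Definition}
\newtheorem{ex}[tm]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\pol}{pol}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}
\title{\bf Residues of forms with poles of arbitrary order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\begin{center}\footnotesize MSC: 14F10, 32S35, 32A27\end{center}

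\section{Introduction}

We show that $L^2$ norms of residues determine the Hodge and weight
filtrations on meromorphic forms of top degree. The poles may have any
order and the polar hypersurface may have any singularities.

Let $M$ be a complex manifold of dimension $n+1\geq2$ and write
$\Omega=\Omega_M^{n+1}$. Let $X\subset M$ be a reduced hypersurface with
local equation $s$. For a form $\omega\in\Omega(X)$ with a simple pole,
Weber \cite[Theorem 1.1]{We} proved that three conditions are equivalent:
$\omega$ lies in $adj_X\cdot\Omega(X)$, where $adj_X$ is the adjoint ideal;
$\Res\omega$ extends holomorphically to a resolution of $X$; and
$\Res\omega$ is square-integrable. The last condition needs no metric,
because the residue has type $(n,0)$.

The first condition has a counterpart for every order of pole. Saito's
theory \cite{Sa2} gives $\Omega(*X)$ a Hodge filtration $F$ and a weight
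filtration $W$. We index them so that $F_p\subset\Omega((p+1)X)$ and
$W_{n+1}=\Omega$. Then
$$F_pW_{n+1+l}=I_p^{W_l}(X)\cdot\Omega((p+1)X),$$
where $I_p^{W_l}(X)$ are Olano's weighted Hodge ideals \cite{Ol}. For large
$l$ they are the Hodge ideals of Musta\c t\u a and Popa \cite{MP1}, while
$I_0^{W_1}(X)=adj_X$. The quotient $W_{n+2}/\Omega$ is the $\cD$-module of
the intersection complex of $X$. We say that $\omega$ has \emph{canonical
singularities of level $p$} if $\omega\in F_pW_{n+2}$.

For a pole of higher order, Leray's residue \cite{Le} is only a cohomology
class. This raises two questions.
\begin{itemize}
\item What replaces the residue form, and does its norm detect canonical
singularities?
\item Does the answer depend on the metric?
\end{itemize}

We record the residues of all holomorphic multiples $h\omega$ at once. A
\emph{residue form of level $p$} on a smooth hypersurface $Y$ is a closed
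$n$-form $R=\sum R_I\otimes\partial^I$, with coefficients in differential
operators acting on $h$, which represents these residues. Its component of
type $(n-j,j)$ is required to have order at most $p-j$; see
\S\ref{forms} for the precise definition. For a metric $\gamma$ on $Y$ and a
coordinate ball $B$ we put
\begin{equation}\label{norm}
\|\Res\omega\|^2_{\gamma,B}
=\inf_R\ \sum_I\int_{Y\cap B}|R_I|^2_\gamma\,dvol_\gamma ,
\end{equation}
where $R$ runs over the residue forms of level $p$ on $Y\cap B$. For $p=0$
the only such form is the usual residue.

Fix $x\in X$. In a small neighbourhood of $x$ the fibres $X_t=s^{-1}(t)$,
$t\ne0$, are smooth. A \emph{family of level $p$} is an expression
\begin{equation}\label{family}
u_t=\sum_{j=0}^p\frac{\eta_j}{(s-t)^{j+1}},\qquad \eta_j\in\Omega .
\end{equation}
It is a \emph{deformation} of $\omega$ if $u_0=\omega$. In the next three
theorems all objects are germs at $x$, and $B$ is a sufficiently small ball
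centred at $x$.

\begin{tm}\label{main}
Let $p\geq0$ and $\omega\in\Omega((p+1)X)$. Choose an arbitrary K\"ahler
metric $\gamma_t$ on each $X_t$, for instance the Euclidean one. The
following are equivalent:
\begin{itemize}
\item[\rm(a)] $\omega$ has canonical singularities of level $p$;
\item[\rm(b)] $\omega$ has a residue form of level $p$ on $X_{\rm reg}$
which extends smoothly to a resolution of $X$;
\item[\rm(c)] $\omega$ has a residue form of level $p$ on $X_{\rm reg}$
which is square-integrable for a hermitian metric on a resolution of $X$;
\item[\rm(d)] $\omega$ has a deformation $u$ of level $p$ for which
$\|\Res u_t\|_{\gamma_t,B}$ stays bounded as $t\to0$.
\end{itemize}
\end{tm}

In (b) and (c) one may prescribe any projective resolution which is an
isomorphism over $X_{\rm reg}$. For $p=0$ the equivalence of (a), (b) and (c)
is Weber's theorem. For general $p$ it follows quickly from Saito's direct
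image theorem. The substantial part is (d), and it extends to all weights.

\begin{tm}\label{weights}
Let $l\geq0$. A form $\omega\in\Omega((p+1)X)$ lies in $F_pW_{n+2+l}$ if and
only if it has a deformation $u$ of level $p$ with
$\|\Res u_t\|^2_{\gamma_t,B}=O(|\log|t||^l)$.
\end{tm}

Both theorems come from the exact growth rate of the residue of an
arbitrary family. A nonzero family has an \emph{order} $\alpha\in\mathbb Q$,
given by the Kashiwara--Malgrange filtration $V$, and a \emph{weight}
$l\in\mathbb Z$, given by the monodromy filtration. They are recalled in
\S\ref{order}.

\begin{tm}\label{growth}
Let $s$ be any nonzero holomorphic germ vanishing at $x$, not necessarily
reduced. Let $u\neq0$ be a family of level $p$, order $\alpha$ and weight
$l$. There are $c,C>0$ such that
$$c\,|t|^{2\alpha-2}\,|\log|t||^{l}\ \leq\ \|\Res u_t\|^2_{\gamma,B}\ \leq\
C\,|t|^{2\alpha-2}\,|\log|t||^{l}$$
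for all small $t\ne0$ and all K\"ahler metrics $\gamma$ on $X_t$.
\end{tm}

The Hodge ideals of $\mathbb Q$-divisors and the higher multiplier ideals
are read off from $V$ \cite{MP2,SY}, so Theorem \ref{growth} describes all of
them by $L^2$ norms. It also characterizes higher rational and higher
Du Bois singularities (Corollary \ref{rational}).

Nothing is assumed about how the metrics vary with $t$. This is possible
because of the following estimate, which is our main analytic tool.

\begin{tm}\label{metric}
Let $B\subset\C^{n+1}$ be the unit ball, let $Y$ be a closed smooth
hypersurface in a neighbourhood of $\overline B$, and let
$\omega\in\Omega((p+1)Y)$ be defined in that neighbourhood. For any two
K\"ahler metrics $\gamma,\gamma'$ on $Y$,
$$\|\Res\omega\|_{\gamma',\frac12B}\leq C\,\|\Res\omega\|_{\gamma,B},$$
where $C$ depends only on $n$ and $p$.
\end{tm}

The closest earlier work is that of Davis, L\H orincz and Yang \cite{DLY}.
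They describe the higher multiplier ideals $\mathcal J_k(s^\alpha)$,
$0\le\alpha<1$, and their weighted versions by poles of Archimedean zeta
functions. This holds in the range $\alpha+k<\wt\alpha+1$, where
$\wt\alpha$ is the minimal exponent. Outside that range they describe $V$ by
the poles of the mixed integrals of a section against \emph{all} other
sections. They also show that the integral of a section against itself
does not suffice. Theorem \ref{growth} uses one positive quantity attached
to the section alone, has no restriction on the range, and gives the
monodromy weight, including negative weights. Our lower estimate rests, as
their theorem does, on Sabbah's nondegeneracy theorem \cite{Sab}. The new
ingredients are the upper estimate and Theorem \ref{metric}.

The model for Theorem \ref{growth} is Schmid's norm estimate \cite{Sch},
together with Varchenko's theory of isolated singularities \cite{Va}.
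Vilonen \cite{Vi} described $W_{n+2}/\Omega$ by residues when the
singularities are isolated. The extension of holomorphic forms of lower
degree is treated by Kebekus and Schnell \cite{KS}.

One limitation should be stated. For $p\geq1$ and the metric which
$X_{\rm reg}$ itself inherits from $M$, we prove only that (a) implies
square-integrability (Corollary \ref{ambient}). The metric of $M$ enters the
equivalence through (d).

\tableofcontents

\section{Residue forms of higher level}\label{forms}

Let $\cD$ be the sheaf of holomorphic differential operators on $M$, filtered
by order. It acts on $\Omega(*X)$ on the right; a vector field acts as minus
the Lie derivative. Fix coordinates $z_0,\dots,z_n$ on $M$.

Let $\nu:Y\to M$ be a holomorphic map from a manifold. A form on $Y$ with
coefficients in $\nu^*\cD$ is a finite sum $R=\sum R_I\otimes\partial^I$. It
assigns to a holomorphic function $h$ the form
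$R(h)=\sum\nu^*(\partial^Ih)R_I$. The rule $(\nabla R)(h)=d(R(h))$ defines a
flat connection:
$$\nabla R=\sum_I dR_I\otimes\partial^I
+\sum_{i,I}\nu^*dz_i\wedge R_I\otimes\partial_i\partial^I .$$
We say that $R$ has \emph{level $p$} if its component of type $(a,b)$ has
order at most $p+a-n$, for all $a,b$. The smooth forms of level $p$ make up
a complex $\cA^\bullet_p$. It is the Dolbeault resolution of the complex
$F_p(\Omega_Y^\bullet\otimes\nu^*\cD)$ of holomorphic forms of level $p$.
Currents of level $p$ give another resolution.

Now let $Y\subset M$ be a smooth hypersurface, given by $y_0=0$ in
coordinates $(y_0,y)$. If the $(n,0)$-component of an $n$-form $R$ is
$\sum r_{I,j}\,dy\otimes\partial_y^I\partial_{y_0}^j$, we define its
\emph{polar part} by
\begin{equation}\label{pol}
\pol(R)=\sum_jc_j\,\frac{j!\,dy_0\wedge dy}{y_0^{j+1}},\qquad
c_j=\sum_I(-\partial_y)^Ir_{I,j}.
\end{equation}
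On holomorphic forms this is the map
$\beta\otimes P\mapsto(\frac{dy_0}{y_0}\wedge\beta)\cdot P$ to
$\Omega(*Y)/\Omega$. It makes $F_p(\Omega_Y^\bullet\otimes\cD)$ a resolution
of $\Omega((p+1)Y)/\Omega$, since the associated graded complex is a Koszul
complex. Hence a closed $R\in\cA_p^n$ has holomorphic $c_j$ and is locally
cohomologous to $\sum c_j\,dy\otimes\partial_{y_0}^j$. Formula (\ref{pol})
makes sense for currents. It is continuous in $R$ and vanishes on
$\nabla$-exact currents.

\begin{df}
A \emph{residue form of level $p$} for $\omega\in\Omega((p+1)Y)$ is a closed
form $R\in\cA^n_p(Y)$ with $\pol(R)=\omega$ modulo $\Omega$.
\end{df}

Residue forms exist, because $\cA_p^\bullet$ is a complex of fine sheaves
with a single cohomology sheaf. Integration by parts shows that $R(h)$
represents the Leray residue of $h\omega$.

Let $R,R'$ be residue forms for $\omega,\omega'$, possibly of different
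levels. For $\varphi\in C_c^\infty(B)$ put
$$\langle\omega,\omega'\rangle_\varphi=\sum_{I,I'}\int_Y
(\partial^I\overline\partial{}^{I'}\varphi)\,R_I\wedge\overline{R'_{I'}} .$$

\begin{lem}\label{CS}
This number does not depend on $R$ and $R'$. For any hermitian metric
$\gamma$ on $Y$,
$$|\langle\omega,\omega'\rangle_\varphi|\leq
C\,\|\Res\omega\|_{\gamma,B}\,\|\Res\omega'\|_{\gamma,B},$$
where $C$ depends only on $\varphi$ and the levels.
\end{lem}

\begin{proof}
Denote the integrand by $\{R,R'\}$. For forms of any degree,
$d\{R,R'\}=\{\nabla R,R'\}\pm\{R,\nabla R'\}$. Two residue forms for $\omega$
differ locally by an exact form, so the first claim follows from a
partition of $\varphi$ and Stokes' theorem. The second is the Cauchy--Schwarz
inequality.
\end{proof}

\section{Extension to a resolution}

\begin{pr}\label{abc}
Conditions {\rm(a)}, {\rm(b)} and {\rm(c)} of Theorem \ref{main} are
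equivalent.
\end{pr}

\begin{proof}
Let $\nu:\overline X\to X\subset M$ be the resolution. By
\cite[5.3.1]{Sa1} the filtered direct image of $\Omega^n_{\overline X}$ is
strict, so
$$R^n\nu_*F_p(\Omega^\bullet_{\overline X}\otimes\nu^*\cD)
=F_p\cH^0\nu_+\Omega^n_{\overline X}.$$
By the decomposition by strict support, the filtered module
$\cH^0\nu_+\Omega^n_{\overline X}$ is the direct sum of $W_{n+2}/\Omega$ and a
module supported on $X_{\rm sing}$. Over $X_{\rm reg}$ the identification is
$\pol$. Under (a), the class of $\omega$ is therefore represented by a closed
smooth form of level $p$ on $\overline X$. This is (b), and (b) implies (c).

Let $R$ be as in (c). The exceptional set has real codimension at least
two. So there are cut-off functions $\chi_\epsilon$, vanishing near it and
equal to $1$ outside its $\epsilon$-neighbourhood, with $d\chi_\epsilon$
locally bounded in $L^2$ as $\epsilon\to0$. Then $d\chi_\epsilon\wedge R\to0$
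in $L^1_{\rm loc}$, and $R$ is a closed current on $\overline X$. Its class
has a component in $F_pW_{n+2}/\Omega$ which agrees with $\omega$ off
$X_{\rm sing}$. By Hartogs' theorem it agrees with $\omega$ everywhere.
\end{proof}

\section{Independence of the metric}

In this section we prove Theorem \ref{metric}. The idea is to place the
operators of bounded order in a variation of Hodge structure. The norm of
a harmonic residue form is then computed by a wedge product, as it is for
$p=0$.

Put $\delta=1-|z|^2$ and $k=2p+2n$. Give $\C^{n+2}$ the standard hermitian
form $Q$ of signature $(1,n+1)$, so that $e=(1,z)$ satisfies $Q(e,e)=\delta$.
The constant bundle $\cV=\Sym^k\C^{n+2}$ on $B$ is the $Q$-orthogonal sum of
$$H_j=e^{k-j}\cdot\Sym^j(e^\perp),\qquad 0\leq j\leq k .$$
The form $(-1)^jQ$ is positive on $H_j$, and these forms define the Hodge
metric. This is the standard polarized complex variation of Hodge
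structure on the ball. The map $P\mapsto P(e^k)$ from $\cD$ to $\cV$ is
compatible with the connections. For $j\leq k$ it identifies $F_j\cD$ with
$H_0\oplus\dots\oplus H_j$. A standard basis vector of $\C^{n+2}$ has squared
Hodge norm at most $2/\delta$, so
\begin{equation}\label{decay}
|\partial^I(e^k)|^2\leq C\delta^{k-2|I|}\leq C\delta^{2n}
\qquad\text{for }|I|\leq p .
\end{equation}

Say that a $\cV$-valued form on $Y\cap B$ has \emph{pure level $j$} if its
$(a,b)$-component has values in $H_{j+a-n}$. Thus $\cA^\bullet_p$ is the sum
of the pure levels $j\leq p$. Let $\gamma_B$ be the restriction of
$-i\partial\overline\partial\log\delta$ to $Y\cap B$. Call a K\"ahler metric
$g$ on $Y\cap B$ \emph{admissible} if it is quasi-isometric to $\gamma_B$.
Such a metric is complete.

We use Deligne's K\"ahler identities \cite[\S\S2, 7]{Zu}. One has
$\nabla=D'+D''$, where $D''$ preserves the pure level and $D'$ lowers it by
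one. The Laplacian of $\nabla$ satisfies
\begin{equation}\label{kahler}
\Delta=2(\nabla D''^*+D''^*\nabla).
\end{equation}
It preserves the pure levels and commutes with the Lefschetz operator and
its adjoint. By completeness it is essentially self-adjoint, and
square-integrable harmonic forms are closed and coclosed. Let $\Pi_g$ be the
projection onto them.

\begin{lem}\label{harmonic}
Let $R$ be a residue form of level $p$ for $\omega$ on $Y\cap B$,
square-integrable for $\gamma_B$ and the Hodge metric. For every admissible
$g$, the form $\Pi_gR$ is a residue form of level $p$ for $\omega$. Its norm
$\|\Pi_gR\|_g$ does not depend on $g$.
\end{lem}

\begin{proof}
The form $R_\tau=\int_0^\tau e^{-\sigma\Delta}R\,d\sigma$ is closed and has
level $p$. By (\ref{kahler}),
$$R-e^{-\tau\Delta}R=\Delta R_\tau=2\nabla D''^*R_\tau$$
as currents. Since $D''^*R_\tau$ has level $p$, this is an identity with
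coefficients in $\cD$, and the right side has zero polar part. Letting
$\tau\to\infty$ proves the first claim.

The reduced $L^2$-cohomology with coefficients in $\cV$ is the same for all
admissible metrics. It vanishes in degree $n-2$, by the argument of
Donnelly--Fefferman and Gromov \cite{DF,Gr}. Indeed, $\gamma_B=d\theta$ with
$\theta$ bounded. If $\beta$ is a square-integrable $\gamma_B$-harmonic
$(n-2)$-form, then $\gamma_B\wedge\beta=\nabla(\theta\wedge\beta)$ is both
harmonic and $L^2$-exact. So it is zero, and $\beta=0$. It follows that for
every admissible $g$ all square-integrable harmonic $n$-forms are
primitive.

Let $\mathbb H$ be the reduced $L^2$-cohomology in degree $n$. It carries the
hermitian form $q(R,R')=i^{n^2}\int Q(R\wedge R')$, which is well defined by
completeness. Let $F_j\mathbb H$ consist of the classes having a closed
square-integrable representative of level $j$. Neither $q$ nor $F$ depends
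on $g$.

Let $\mathbb H_j$ be the space of $g$-harmonic forms of pure level $j$. Since
$\Pi_g$ preserves the pure levels, $F_j\mathbb H=\bigoplus_{i\leq j}\mathbb H_i$.
The spaces $\mathbb H_j$ are mutually $q$-orthogonal. On a primitive form of
type $(a,n-a)$ with values in $H_{j+a-n}$, the pointwise Hodge--Riemann
relation gives the sign $(-1)^{n-a}(-1)^{j+a-n}=(-1)^j$. Hence $(-1)^jq$ is
the squared $L^2$ norm on $\mathbb H_j$, and
$$\mathbb H_j=F_j\mathbb H\cap(F_{j-1}\mathbb H)^{\perp_q}.$$
So the decomposition of $\mathbb H$ and the norm of each summand are
independent of $g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{metric}]
The $L^2$ norm of an $n$-form on $Y$ does not change when the metric is
multiplied by a constant. As $Y\cap\overline B$ is compact, we may assume
that $\gamma$ and $\gamma'$ dominate the Euclidean metric there. The metrics
$g=\gamma+\gamma_B$ and $g'=\gamma'+\gamma_B$ are admissible. With constants
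depending only on $n$,
$$\gamma\leq g\leq C\delta^{-2}\gamma\quad\text{on }Y\cap B,\qquad
\gamma'\leq g'\leq C\gamma'\quad\text{on }Y\cap\tfrac12B .$$
Let $R$ be a residue form of level $p$ on $Y\cap B$ with finite
$\gamma$-norm. We have
$|R_I|^2_g\,dvol_g\leq C\delta^{-2n}|R_I|^2_\gamma\,dvol_\gamma$, and
(\ref{decay}) cancels the factor $\delta^{-2n}$. On $\frac12B$ the Hodge norm
on $F_p\cD$ is comparable with the norm in the basis $\partial^I$. For
$R'=\Pi_{g'}R$, Lemma \ref{harmonic} gives
\begin{align*}
\sum_I\int_{Y\cap\frac12B}|R'_I|_{\gamma'}^2\,dvol_{\gamma'}
&\leq C\|\Pi_{g'}R\|^2_{g'}=C\|\Pi_gR\|_g^2\\
&\leq C\|R\|^2_g\leq C'\sum_I\int_{Y\cap B}|R_I|^2_\gamma\,dvol_\gamma .
\end{align*}
All constants depend only on $n$ and $p$.
\end{proof}

By dilation the theorem holds for any ball, with a constant depending also
on the radius.

\section{Order and weight}\label{order}

From here to the end of \S\ref{lower}, $s$ need not be reduced. Let $\cB$ be
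the sheaf of all families (\ref{family}), and let $F_p\cB$ consist of those
of level $p$. It is a right $\cD$-module, the direct image of $\Omega$ under
the graph embedding of $s$. Differentiation $\partial_t$ and multiplication
by $t$ act on it, holomorphic terms being discarded. Multiplication by $t$
multiplies the leading coefficient by $s$, so it is injective and preserves
the order of the pole. We use the following known facts.

\begin{itemize}
\item[(V1)] The Kashiwara--Malgrange filtration $V^\alpha\cB$ is a decreasing
exhaustive filtration by $\cD$-submodules, indexed discretely by
$\mathbb Q$. One has $\partial_tV^\alpha\subset V^{\alpha-1}$ and
$tV^\alpha\subset V^{\alpha+1}$, the latter with equality for $\alpha>0$.
The operator
$$N=t\partial_t-\alpha+1$$
is nilpotent on $\Psi_\alpha=V^\alpha/V^{>\alpha}$. Since $\cB$ has no
$t$-torsion, $t:\Psi_\alpha\to\Psi_{\alpha+1}$ is injective for every
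$\alpha$ \cite[\S3.1]{Sa1}.

\item[(V2)] Let $W$ be the monodromy filtration of $N$, centred at $0$. Up
to a shift of indices, $(\bigoplus_{0<\alpha\leq1}\Psi_\alpha,F,W)$ underlies
the mixed Hodge module of nearby cycles, and $N$ is a morphism to its Tate
twist by $-1$. Morphisms of mixed Hodge modules are strict for $F$ and $W$
\cite{Sa1,Sa2}.

\item[(V3)] If $s$ is reduced, $u\mapsto u_0$ induces an isomorphism
$\Psi_1/N\Psi_1\simeq\Omega(*X)/\Omega$. For $p,l\geq0$ the image of
$F_pW_l\Psi_1$ is $F_pW_{n+2+l}/\Omega$ (\cite[\S2]{Sa2}; see
\cite{MP2,Ol} for the explicit formula).
\end{itemize}

Let $u\neq0$ be a germ at $x$. Its \emph{order} is the largest $\alpha$ with
$u\in V^\alpha$. It is finite, for otherwise the leading coefficient of $u$
would be divisible by every power of $s$. Take $k\in\mathbb Z$ with
$0<\alpha+k\leq1$. By (V1), $t^ku$ is a well-defined family of order
$\alpha+k$ and of the same level. The \emph{weight} of $u$ is the least $l$
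for which the class of $t^ku$ lies in $W_l\Psi_{\alpha+k}$.

Multiplication by $t$ multiplies the norm of the residue by $|t|$. So it is
enough to prove Theorem \ref{growth} for $0<\alpha\leq1$, and we assume this
until the end of \S\ref{lower}.

Put $K_m=\ker N^{m+1}\subset\Psi_\alpha$ for $m\geq0$, and $K_m=0$ for $m<0$.
The Jordan form of $N$ shows that $W_l=\sum_{j\geq0}N^jK_{l+2j}$. By
strictness,
\begin{equation}\label{jordan}
F_pW_l\Psi_\alpha=\sum_{j\geq0}N^jF_{p-j}K_{l+2j}.
\end{equation}

\section{Logarithmic representatives}\label{log}

Shrink $M$ around $x$. Let $\mu:\wt M\to M$ be a projective log-resolution
which is an isomorphism off $s=0$. We write $s$ also for $s\circ\mu$, and a
tilde marks the objects of \S\ref{order} formed on $\wt M$. Let
$\sum m_iE_i$ be the divisor of $s$ and let $E=\sum E_i$. Put
$$\epsilon_i=\lceil\alpha m_i\rceil-\alpha m_i,\qquad
S=\{i:\epsilon_i=0\},\qquad
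G=\sum(\lceil\alpha m_i\rceil-m_i)E_i .$$
In this section and the next, $z_0,\dots,z_n$ are local coordinates on
$\wt M$ with $s=z_0^{m_0}\cdots z_r^{m_r}$. In such a chart we regard $S$ as a
subset of $\{0,\dots,r\}$ and write $z_J=\prod_{i\in J}z_i$.

Let $L^\bullet=\Omega^\bullet_{\wt M}(\log E)(-G)$. For $m\geq0$ let
$L_m^\bullet\subset L^\bullet$ be spanned by the forms containing at most $m$
factors $dz_i/z_i$ with $i\in S$. Let
$$C^\bullet=L^\bullet\big/\tfrac{ds}s\wedge L^{\bullet-1}$$
be the relative complex, and let $C_m^\bullet$ be the image of $L_m^\bullet$.
In the monomial frame of $\cO(-G)$ the differential is
$d+\sum\epsilon_i\frac{dz_i}{z_i}\wedge$ modulo $\frac{ds}s$. Hence
$C_m^\bullet$ is a subcomplex.

\begin{pr}\label{rep}
Let $u\in F_pV^\alpha\cB$ be a germ at $x$ whose class lies in $K_m$. Over a
neighbourhood of $x$ there is an $n$-form $R$ of level $p$ on
$\wt M\setminus E$, with coefficients in $\mu^*\cD$, such that
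\begin{itemize}
\item $R|_{X_t}$ is a residue form for $u_t$ for all $t\neq0$;
\item locally on $\wt M$, each $R_I$ is a finite sum of products of a smooth
form on $\wt M$ of type $(0,b)$ and a section of $L_m^{n-b}$.
\end{itemize}
\end{pr}

We begin with a local statement. Filtered resolutions of nearby cycles by
relative logarithmic forms are found in \cite{CM,Ch}, and the kernels of the
powers of $N$ are studied in \cite{SZ,Ch}. We prove the version we need.
The term $C^a\otimes\wt\cD$ is filtered by $C^a\otimes F_{p+a-n}\wt\cD$.

\begin{lem}\label{kernel}
The map $\beta\otimes P\mapsto\frac{ds\wedge\beta}{s-t}\cdot P$ makes
$C_m^\bullet\otimes\wt\cD$ a filtered resolution of
$$\mathcal K_m=\{u\in V^\alpha\wt\cB:\ N^{m+1}u\in V^{>\alpha}\wt\cB\},$$
with the filtration induced from $\wt\cB$.
\end{lem}

\begin{proof}
For every $\alpha>0$, the module $V^\alpha\wt\cB$ is generated by
$$\zeta=\prod_{i\leq r}z_i^{\lceil\alpha m_i\rceil-1}\frac{dz}{s-t}$$
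(\cite[\S3]{Sa2}, \cite[\S2]{BS}). This is the image of a generator of $C^n$.
In particular $V^{>\alpha}$ is generated by $\zeta z_S$.

\emph{The whole complex.} Let $\xi_i$ be the symbol of $\partial_i$. The
complex $\Gr^F(C^\bullet\otimes\wt\cD)$ has differential $\sum\xi_i\,dz_i\wedge$.
It is the Koszul complex of the regular sequence formed by
$z_i\xi_i/m_i-z_0\xi_0/m_0$ for $1\leq i\leq r$ and $\xi_i$ for $i>r$. Its only
cohomology, in degree $n$, is
$$\cR=\cO[\xi_0,\dots,\xi_r,\tau]\big/(z_i\xi_i-m_i\tau)_{i\leq r}.$$
By flatness we may compute in $\cR$ with polynomial coefficients and omit the
variables $z_i$, $i>r$. A basis is then given by the monomials
\begin{equation}\label{monomial}
\tau^k\prod_{i\leq r}z_i^{a_i}\xi_i^{b_i},\qquad a_ib_i=0 .
\end{equation}
So $s$ is not a zero divisor in $\cR$. The map $\cR\to\Gr^F\wt\cB$ is an
isomorphism off $E$, hence injective. Therefore $C^\bullet\otimes\wt\cD$ is a
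filtered resolution of $V^\alpha\wt\cB$. Applying this also to a slightly
larger $\alpha$, we get $\Gr^FV^\alpha=\cR$ and $\Gr^FV^{>\alpha}=z_S\cR$.

\emph{The subcomplexes.} Put $\overline L_j=L_j/L_{j-1}$, with $L_{-1}=0$, and
$E_J=\bigcap_{i\in J}E_i$. Taking residues identifies $\overline L{}_j^{a+j}$
with the sum, over $J\subset S$ with $|J|=j$, of the twisted sheaves of
$a$-forms on $E_J$ with logarithmic poles along the $E_i$, $i\notin S$. Up
to nonzero constants, $\frac{ds}s\wedge$ becomes the \v Cech restriction map.
Thus
$\overline L{}_0^a\to\overline L{}_1^{a+1}\to\overline L{}_2^{a+2}\to\cdots$
is exact at $\overline L_j$ for $j\geq1$. For $j\geq1$ we obtain Steenbrink's
exact sequence \cite{St}
$$0\to C_j^\bullet/C^\bullet_{j-1}\to\overline L{}_{j+1}^{\bullet+1}
\to\overline L{}_{j+2}^{\bullet+2}\to\cdots .$$
Each summand of $\Gr^F(\overline L{}^\bullet_j\otimes\wt\cD)$ is a Koszul
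complex on $\cO_{E_J}[\xi]$. Its sequence consists of $z_i\xi_i$ for
$i\leq r$, $i\notin S$, and of $\xi_i$ for the remaining $i\notin J$. This
sequence is regular, so the cohomology lies in degree $n+1$. Hence
$\Gr^F((C_j/C_{j-1})\otimes\wt\cD)$ has cohomology only in degree $n$. The
same then holds for $C/C_m$. By the long exact sequence it holds for $C_m$,
and the cohomology for $C_m$ injects into $\cR$.

So $C_m^\bullet\otimes\wt\cD$ is a filtered resolution of a submodule
$\mathcal K'_m\subset V^\alpha\wt\cB$, with the induced filtration. This
submodule is generated by $\zeta_J=\zeta z_{S\setminus J}$ for $J\subset S$,
$|J|\leq m+1$.

\emph{Identification with the kernel.} A direct computation gives
$\zeta\cdot z_i\partial_i=m_iN\zeta-\epsilon_i\zeta$. Thus $N$ acts on $\cR$ as
$\tau$, and $m_iN\zeta_J=\zeta_{J\setminus\{i\}}\cdot\partial_i$ for $i\in J$.
Since $\zeta_\emptyset\in V^{>\alpha}$, we get
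$\mathcal K'_m\subset\mathcal K_m$.

Conversely, the symbol of an element of $\mathcal K_m$ is carried into
$z_S\cR$ by $\tau^{m+1}$. The monomial (\ref{monomial}) is divisible by $z_A$
exactly when $k\geq\#\{i\in A:a_i=0\}$. So its product with $\tau^{m+1}$ is
divisible by $z_S$ exactly when the monomial itself is divisible by some
$z_{S\setminus J}$ with $|J|\leq m+1$. Hence
$\Gr^F\mathcal K_m\subset\Gr^F\mathcal K'_m$, and the two modules are equal.
\end{proof}

\begin{proof}[Proof of Proposition \ref{rep}]
The direct image $\mu_+\wt\cB$ is bistrict for $F$ and $V$, and it is the sum
of $\cB$ and terms supported on $t=0$ (\cite[3.3.17, 5.3.1]{Sa1},
\cite[\S3]{BS}). The latter terms have $V^\beta=0$ for $\beta>0$. Thus
\begin{equation}\label{push}
\mu_+(V^\beta\wt\cB,F)=(V^\beta\cB,F)\qquad\text{for }\beta>0 .
\end{equation}
Moreover $\cH^0\mu_+\wt\Psi=\Psi$ as mixed Hodge modules \cite[2.14]{Sa2},
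where $\Psi$ denotes the sum over $0<\alpha\leq1$.

We claim that $\cH^0\mu_+\wt K_m\to K_m$ is surjective. Let $\mathcal I$ and
$\mathcal Q$ be the image and cokernel of $N^{m+1}:\wt\Psi\to\wt\Psi(-m-1)$.
The image of $K_m$ in $\cH^0\mu_+\mathcal I$ vanishes in $\Psi(-m-1)$, so it
lies in the image of $\cH^{-1}\mu_+\mathcal Q$. With weights centred at $0$,
the Jordan form shows that $K_m$ has weights $\leq m$ and that $\mathcal Q$
has weights $\geq m+2$. Then $\cH^{-1}\mu_+\mathcal Q$ has weights $\geq m+1$.
So $K_m$ maps to zero in $\cH^0\mu_+\mathcal I$, which proves the claim.

The surjection is strict for $F$, and $\mu_+\wt K_m$ is a strict complex.
Apply $\mu_+$ to $0\to V^{>\alpha}\wt\cB\to\mathcal K_m\to\wt K_m\to0$ and use
(\ref{push}) for $V^{>\alpha}$. It follows that $u$ comes from
$\cH^0F_p\,\mu_+\mathcal K_m$. By Lemma \ref{kernel} this sheaf is
$R^n\mu_*F_p(C_m^\bullet\otimes\mu^*\cD)$. Represent the class by a Dolbeault
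cocycle, and lift its coefficients from $C_m$ to $L_m$ by a partition of
unity. The resulting form $R$ is closed on each $X_t$. On $X_t$ the map of
Lemma \ref{kernel} becomes $\pol$, so the polar part of $R|_{X_t}$ is $u_t$.
\end{proof}

\section{The upper estimate}\label{upper}

Put $T=-\log|s|^2$. On $X_t$ this is the constant $2|\log|t||$. We show that
each logarithmic pole costs a factor $T$ in the squared norm, and that each
application of $N$ gains a factor $T^{-2}$.

\begin{lem}\label{GM}
Let $R$ be a smooth $n$-form of level $p$ on $\{s\ne0\}$ which restricts to a
residue form for $u_t$ on every $X_t$. Let $v$ be a smooth vector field of
type $(1,0)$ with $v(s)=s$, and put
$\mathcal L_v=\iota_v\nabla+\nabla\iota_v$. Then $\mathcal L_vR$ has level
$p+1$ and restricts to a residue form for $t\partial_tu_t$.
\end{lem}

\begin{proof}
The contraction $\iota_v$ raises the level by at most one. The operator
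$\mathcal L_v$ commutes with $\nabla$ and preserves the ideal
$(ds,d\overline s)$. So $\mathcal L_vR$ is closed on the fibres. Changing $v$
by a field tangent to the fibres changes the restriction by an exact form.
To compute the polar part we may therefore work locally, with $y_0=s$ and
$v=y_0\partial_{y_0}$. The coefficients $c_j(y,t)$ in (\ref{pol}) are then
replaced by $t(\partial_tc_j+c_{j-1})$. This is the action of $t\partial_t$ on
$\sum c_j\,j!\,dy_0\wedge dy/(y_0-t)^{j+1}$.
\end{proof}

\begin{pr}\label{Nj}
Let $u$ be as in Proposition \ref{rep} and let $j\geq0$. For small $B$, with
the norm taken at level $p+j$,
$$\|\Res(N^ju)_t\|^2_{\gamma,B}\leq C|t|^{2\alpha-2}\,T^{m-2j}$$
for all small $t\ne0$ and all K\"ahler metrics $\gamma$ on $X_t$.
\end{pr}

\begin{proof}
By Theorem \ref{metric} we may choose the metrics. Cover the part of $E$
over a small closed ball by finitely many relatively compact charts as in
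\S\ref{log}, in which $\rho_i=-\log|z_i|^2\geq1$ for $i\leq r$. They cover the
corresponding part of $X_t$ for small $t$. Over this ball, $\wt M\setminus E$
has a K\"ahler metric of Poincar\'e type \cite[\S3]{Zu}. In each chart it is
quasi-isometric to the metric with orthonormal frame
$$e_i=\rho_iz_i\partial_i\quad(i\leq r),\qquad e_i=\partial_i\quad(i>r).$$
We use its restriction to $X_t$.

Call a function \emph{tame} if it is bounded and remains so after applying
any product of the $e_i$ and $\overline e_i$. Call a tensor tame if its
coefficients in this frame are tame. Smooth functions and forms on $\wt M$
are tame. Since $e_i\rho_i=-\rho_i$ and $T=\sum m_i\rho_i$, so are $1/\rho_i$
and $\rho_i/T$. So is every branch of $z_i^\epsilon\rho_i^k$ with $\epsilon>0$.
It follows that the frames of two charts differ by a tame matrix.

For a Laurent monomial $\kappa$ in the $\rho_i$ and $T$, let $\cT(\kappa)$
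consist of the forms $\sum R_I\otimes\partial^I$ with all $R_I/\kappa$ tame.
The form $d\kappa/\kappa$ and the differentials of the coframe are tame.
Therefore $\cT(\kappa)$ is stable under $\nabla$ and under contraction with
tame vector fields.

Glue the fields $\sum_{i\leq r}e_i$ by a partition of unity on $\wt M$. We
get a tame field $w$ with $w(s)=Ts$. Put $v=w/T$. The operators
$\mathcal L_v$ and $T^{-1}\mathcal L_w$ preserve the ideal
$(ds,d\overline s)$ and agree modulo it. Let $R$ be given by Proposition
\ref{rep}, and put $R^\circ=s^{1-\alpha}R$ for a local branch of the power. By
Lemma \ref{GM}, the single-valued form
$$R^{(j)}=s^{\alpha-1}(T^{-1}\mathcal L_w)^jR^\circ$$
restricts to a residue form of level $p+j$ for $(N^ju)_t$.

We estimate it on the part of a chart where $\rho_0$ is the largest of the
$\rho_i$; the other parts are symmetric. The form $R^\circ$ is a sum of terms
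$$\prod_{i\notin S}z_i^{\epsilon_i}\cdot
\bigwedge_{i\in J\cup J'}\frac{dz_i}{z_i}\wedge(\text{smooth}),\qquad
J\subset S,\quad|J|\leq m,\quad J'\cap S=\emptyset .$$
Modulo $ds$ we may replace $dz_0/z_0$ by
$-\sum_{i=1}^r(m_i/m_0)\,dz_i/z_i$. This keeps $|J|\leq m$ and arranges
$0\notin J$. The factors $z_i^{\epsilon_i}dz_i/z_i$ with $i\notin S$ are tame, so
each term lies in $\cT(\rho_J)$, where $\rho_J=\prod_{i\in J}\rho_i$. The
operator $T^{-1}\mathcal L_w$ maps $\cT(\kappa)$ to $\cT(\kappa/T)$. Hence
$$\big|R^{(j)}|_{X_t}\big|\leq C|t|^{\alpha-1}T^{-j}
\sum_{J\subset\{1,\dots,r\},\ |J|\leq m}\rho_J .$$

This part of $X_t$ projects to the coordinates $z_1,\dots,z_n$ with at most
$m_0$ sheets. As $\rho_0$ is largest, the length of $dz_0/(z_0\rho_0)$ on a
tangent vector to $X_t$ is bounded by a constant times the sum of the
lengths of the $dz_i/(z_i\rho_i)$, $1\leq i\leq r$. So the volume form is at
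most a constant times $\prod_{i=1}^r\rho_i^{-2}\,d\rho_i\,d\arg z_i$ times
Lebesgue measure in the remaining variables. Since $1\leq\rho_i\leq T$, the
integral of $\rho_J^2$ is $O(T^{|J|})=O(T^m)$.
\end{proof}

\begin{cor}\label{up}
Let $u\in F_pV^\alpha\cB$. Uniformly in the K\"ahler metric $\gamma$:
\begin{itemize}
\item[\rm(i)] if $u\in V^{>\alpha}$, then
$\|\Res u_t\|_{\gamma,B}=O(|t|^{\alpha-1+\epsilon})$ for some $\epsilon>0$;
\item[\rm(ii)] if the class of $u$ lies in $W_l\Psi_\alpha$, then
$\|\Res u_t\|^2_{\gamma,B}=O(|t|^{2\alpha-2}T^l)$.
\end{itemize}
\end{cor}

\begin{proof}
For (i), apply Proposition \ref{Nj} with $j=0$, large $m$ and a slightly
larger $\alpha$. If $\alpha=1$, first divide $u$ by $t$. For (ii), use
(\ref{jordan}) to write $u=\sum_jN^ju^{(j)}+u'$. Here
$u^{(j)}\in F_{p-j}V^\alpha$ has class in $K_{l+2j}$, and
$u'\in F_pV^{>\alpha}$. Apply Proposition \ref{Nj} with $m=l+2j$ to each
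$u^{(j)}$, and (i) to $u'$.
\end{proof}

This is the upper bound of Theorem \ref{growth}.

\section{The lower estimate}\label{lower}

For germs $u,u'\in V^\alpha\cB$ and a test function $\varphi$ supported near
$x$, put
$$\Phi_{u,u'}(t)=|t|^{2-2\alpha}\langle u_t,u'_t\rangle_\varphi .$$
Computing with the local residue forms
$\sum c_j(y,t)\,dy\otimes\partial_{y_0}^j$, where $y_0=s$, one finds
$\partial_t\langle u_t,u_t'\rangle_\varphi
=\langle\partial_tu_t,u'_t\rangle_\varphi$, and likewise for the conjugate.
Therefore
\begin{equation}\label{ode}
t\partial_t\Phi_{u,u'}=\Phi_{Nu,u'},\qquad
\overline t\partial_{\overline t}\Phi_{u,u'}=\Phi_{u,Nu'} .
\end{equation}
We need only the leading term of Barlet's expansion \cite{Ba} of this
function, and it follows from the upper estimate.

\begin{lem}\label{poly}
If the support of $\varphi$ is small enough, then
$\Phi_{u,u'}(t)=P(\log|t|)+O(|t|^\epsilon)$ for a polynomial $P$ and some
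$\epsilon>0$.
\end{lem}

\begin{proof}
Write $\log t=\sigma+i\theta$. The operator $N$ is nilpotent on $\Psi_\alpha$.
By (\ref{ode}), Lemma \ref{CS} and Corollary \ref{up}, all derivatives of
$\Phi$ in $(\sigma,\theta)$ of some large order $k$ are $O(e^{\epsilon\sigma})$
as $\sigma\to-\infty$. Since $\Phi$ is periodic in $\theta$, it differs from
its mean over $\theta$ by $O(e^{\epsilon\sigma})$. Integrating the $k$-th
derivative of the mean $k$ times in $\sigma$ gives the claim.
\end{proof}

The module $\cB$, regarded as a module on $M\times\C$, has a standard
nondegenerate pairing with values in currents. For $u=\eta/(s-t)$ and
$u'=\eta'/(s-t)$, its value on $\varphi\,\chi(t)$ is
$\int_M\varphi\,\chi(s)\,\eta\wedge\overline{\eta'}$. Away from $t=0$ it is given,
up to sign, by
$\langle u_t,u'_t\rangle_\varphi\,dt\wedge d\overline t$. For simple poles this
is Fubini's theorem, and the general case follows by differentiating in $t$
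and $\overline t$.

Let $\chi$ be a cut-off function equal to $1$ near $t=0$. Sabbah's theorem
\cite{Sab} states that
\begin{equation}\label{mellin}
\mathop{\rm res}_{\lambda=-\alpha}\int|t|^{2\lambda}\chi(t)\,
\langle u_t,u'_t\rangle_\varphi\,dt\wedge d\overline t
\end{equation}
defines a current-valued pairing on $\Psi_\alpha$ which identifies
$\Psi_\alpha$ with its hermitian dual, compatibly with $N$. Hermitian duality
is exact on regular holonomic modules \cite{Ka}, so it respects monodromy
filtrations. Hence the annihilator of $W_{-l}\Psi_\alpha$ is
$W_{l-1}\Psi_\alpha$.

\begin{proof}[Proof of Theorem \ref{growth}]
Only the lower bound remains. The class of $u$ does not lie in $W_{l-1}$ at
$x$. So there is $u'\in V^\alpha$, with class in $W_{-l}$, whose pairing with
$u$ is a current with nonzero germ at $x$. Choose $\varphi$ with arbitrarily
small support in $B$ such that (\ref{mellin}) is not zero. The polynomial $P$
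of Lemma \ref{poly} is then nonzero, since otherwise the integral in
(\ref{mellin}) would be holomorphic at $\lambda=-\alpha$. Thus
$|\Phi_{u,u'}(t)|\geq c>0$ for all small $t$. Lemma \ref{CS} and Corollary
\ref{up}, applied to $u'$, give
$$c\,|t|^{2\alpha-2}\leq|\langle u_t,u'_t\rangle_\varphi|
\leq C\,\|\Res u_t\|_{\gamma,B}\;|t|^{\alpha-1}T^{-l/2},$$
with $C$ independent of $\gamma$. Squaring gives the lower bound.
\end{proof}

\section{Higher adjoint ideals}

We return to a reduced equation $s$.

\begin{proof}[Proof of Theorems \ref{weights} and \ref{main}]
Let $\omega\in F_pW_{n+2+l}$. By (V3) there is $u\in F_pV^1$, with class in
$W_l$, such that $\eta=\omega-u_0$ is holomorphic. We have
$F_0\cB\subset V^{>0}$, so $s\eta/(s-t)=t\cdot\eta/(s-t)$ lies in $V^{>1}$.
Adding it to $u$, we may assume $u_0=\omega$. Corollary \ref{up} gives the
required bound.

Conversely, let $u$ be a deformation satisfying the bound. By Theorem
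\ref{growth} it lies in $V^1$ and its class lies in $W_l$. By (V3),
$\omega=u_0\in F_pW_{n+2+l}$. This proves Theorem \ref{weights}. Its case
$l=0$ and Proposition \ref{abc} give Theorem \ref{main}.
\end{proof}

\begin{cor}\label{ambient}
If $\omega$ has canonical singularities of level $p$, then near $x$ it has a
residue form of level $p$ on $X_{\rm reg}$ which is square-integrable for the
metric induced from $M$.
\end{cor}

\begin{proof}
Take a deformation as in (d), with Euclidean metrics. The proof of Theorem
\ref{metric} gives residue forms on $X_t\cap B$ which have bounded norms and
are harmonic for the restrictions of one fixed metric on $B$. Near a point
of $X_{\rm reg}$ the fibres $X_t$ converge smoothly to $X$. By elliptic
estimates, a subsequence of these forms converges in $C^\infty_{\rm loc}$ to a
residue form for $\omega$. Fatou's lemma bounds its norm on $\frac12B$.
\end{proof}

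Let $\wt\alpha$ be the minimal exponent of $s$ at $x$. The germ $X$ is
$p$-Du Bois if and only if $\wt\alpha\geq p+1$ \cite{MOPW,JKSY}, and
$p$-rational if and only if $\wt\alpha>p+1$ \cite{FL,MP3}.

\begin{cor}\label{rational}
Let $u_t=dz_0\wedge\dots\wedge dz_n/(s-t)^{p+1}$. Then $\wt\alpha>p+1$ if and
only if $\|\Res u_t\|_{\gamma_t,B}$ is bounded. Moreover $\wt\alpha\geq p+1$ if
and only if this norm grows at most like a power of $|\log|t||$.
\end{cor}

\begin{proof}
For $0<\alpha\leq1$, the conditions $\wt\alpha\geq p+\alpha$, $u\in V^\alpha$ and
$F_p\cB\subset V^\alpha$ are equivalent (\cite{Sa3}, \cite[\S2]{CM}). With
Theorem \ref{growth} this gives the second statement. It also shows that
$\wt\alpha>p+1$ is equivalent to $\partial_tu\in V^{>0}$. By (V1) this means
that $u\in V^1$ and $Nu\in V^{>1}$. In that case the class of $u$ lies in
$K_0\subset W_0$, and the norm is bounded.

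Conversely, if the norm is bounded, then $F_p\cB\subset V^1$ and the class of
$u$ lies in $F_pW_0$. Since $NF_{p-1}\cB\subset tF_p\cB\subset V^2$, the terms
with $j\geq1$ in (\ref{jordan}) vanish. So the class of $u$ lies in $K_0$.
\end{proof}

\section{Two examples}

We write $dz=dz_0\wedge\dots\wedge dz_n$ and use the Euclidean metric.

\begin{ex}[Normal crossings]
Let $s=z_0\cdots z_n$ and $u_t=dz/(s-t)$. The residue is
$\frac{dz_1}{z_1}\wedge\dots\wedge\frac{dz_n}{z_n}$, whose squared norm is
comparable to $|\log|t||^n$. So $u$ has order $1$ and weight $n$. For $p\geq1$
the family $t^p\partial_t^pu=N(N-1)\cdots(N-p+1)u$ has order $1$ and weight
$n-2$. Therefore
$$\Big\|\Res\frac{dz}{(s-t)^{p+1}}\Big\|^2\asymp|t|^{-2p}\,|\log|t||^{n-2}.$$
For the node, $n=1$, the power of the logarithm is negative.
\end{ex}

\begin{ex}[The quadratic cone]
Let $s=z_0^2+z_1^2+z_2^2$ and $u_t=dz/(s-t)^2$. Here $\wt\alpha=3/2$, so $u$ has
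order $1/2$. The monodromy is semisimple, so the weight is $0$, and
$\|\Res u_t\|^2\asymp|t|^{-1}$.

Holomorphic residue forms cannot achieve this rate. If $R$ is one, the
average of $R(1)$ over $SO(3)$ is a constant multiple of $dz/ds$. The period
of $dz/ds$ on the vanishing cycle is proportional to $t^{1/2}$, and the period
of $R(1)$ is its derivative. So the constant is $1/(2t)$. Averaging does not
increase the norm, and the norm of $dz/ds$ is bounded below. Hence the
squared norm of $R$ is at least $c|t|^{-2}$. Thus the components of mixed
type in (\ref{norm}) are needed even for the ordinary double point of a
surface.
\end{ex}

\begin{thebibliography}{MOPW}\small

\bibitem[Ba]{Ba} D.~Barlet, D\'eveloppement asymptotique des fonctions obtenues
par int\'egration sur les fibres, Invent. Math. 68 (1982).

\bibitem[BS]{BS} N.~Budur, M.~Saito, Multiplier ideals, $V$-filtration, and
spectrum, J. Algebraic Geom. 14 (2005).

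\bibitem[Ch]{Ch} Q.~Chen, Limits of Hodge structures via holonomic
$\cD$-modules, arXiv:2103.03983.

\bibitem[CM]{CM} Q.~Chen, M.~Musta\c t\u a, A birational description of the
minimal exponent, arXiv:2502.07233.

\bibitem[DLY]{DLY} D.~Davis, A.~C.~L\H orincz, R.~Yang, Archimedean zeta
functions, singularities, and Hodge theory, arXiv:2412.07849.

\bibitem[DF]{DF} H.~Donnelly, C.~Fefferman, $L^2$-cohomology and index theorem
for the Bergman metric, Ann. of Math. 118 (1983).

\bibitem[FL]{FL} R.~Friedman, R.~Laza, Higher Du Bois and higher rational
singularities, with an appendix by M.~Saito, Duke Math. J. 173 (2024).

\bibitem[Gr]{Gr} M.~Gromov, K\"ahler hyperbolicity and $L_2$-Hodge theory,
J. Differential Geom. 33 (1991).

\bibitem[JKSY]{JKSY} S.-J.~Jung, I.-K.~Kim, M.~Saito, Y.~Yoon, Higher Du Bois
singularities of hypersurfaces, Proc. London Math. Soc. 125 (2022).

\bibitem[Ka]{Ka} M.~Kashiwara, Regular holonomic $\cD$-modules and
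distributions on complex manifolds, Adv. Stud. Pure Math. 8 (1987).

\bibitem[KS]{KS} S.~Kebekus, C.~Schnell, Extending holomorphic forms from the
regular locus of a complex space to a resolution of singularities,
J. Amer. Math. Soc. 34 (2021).

\bibitem[Le]{Le} J.~Leray, Le calcul diff\'erentiel et int\'egral sur une
vari\'et\'e analytique complexe, Bull. Soc. Math. France 87 (1959).

\bibitem[MOPW]{MOPW} M.~Musta\c t\u a, S.~Olano, M.~Popa, J.~Witaszek, The
Du Bois complex of a hypersurface and the minimal exponent, Duke Math. J.
172 (2023).

\bibitem[MP1]{MP1} M.~Musta\c t\u a, M.~Popa, Hodge ideals, Mem. Amer. Math.
Soc. 262 (2019).

\bibitem[MP2]{MP2} M.~Musta\c t\u a, M.~Popa, Hodge ideals for
$\mathbb Q$-divisors, $V$-filtration, and minimal exponent, Forum Math. Sigma
8 (2020).

\bibitem[MP3]{MP3} M.~Musta\c t\u a, M.~Popa, On $k$-rational and $k$-Du Bois
local complete intersections, Algebr. Geom. 12 (2025).

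\bibitem[Ol]{Ol} S.~Olano, Weighted Hodge ideals of reduced divisors, Forum
Math. Sigma 11 (2023).

\bibitem[Sab]{Sab} C.~Sabbah, Vanishing cycles and Hermitian duality,
Tr. Mat. Inst. Steklova 238 (2002), 204--223.

\bibitem[Sa1]{Sa1} M.~Saito, Modules de Hodge polarisables, Publ. RIMS 24
(1988).

\bibitem[Sa2]{Sa2} M.~Saito, Mixed Hodge modules, Publ. RIMS 26 (1990).

\bibitem[Sa3]{Sa3} M.~Saito, Hodge ideals and microlocal $V$-filtration,
arXiv:1612.08667.

\bibitem[SZ]{SZ} M.~Saito, S.~Zucker, The kernel spectral sequence of
vanishing cycles, Duke Math. J. 61 (1990).

\bibitem[Sch]{Sch} W.~Schmid, Variation of Hodge structure: the singularities
of the period mapping, Invent. Math. 22 (1973).

\bibitem[SY]{SY} C.~Schnell, R.~Yang, Higher multiplier ideals, J. Reine
Angew. Math. 832 (2026).

\bibitem[St]{St} J.~Steenbrink, Limits of Hodge structures, Invent. Math. 31
(1976).

\bibitem[Va]{Va} A.~N.~Varchenko, Asymptotic Hodge structure in the vanishing
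cohomology, Math. USSR Izv. 18 (1982).

\bibitem[Vi]{Vi} K.~Vilonen, Intersection homology $\cD$-module on local
complete intersections with isolated singularities, Invent. Math. 81 (1985).

\bibitem[We]{We} A.~Weber, Residue forms on singular hypersurfaces, Michigan
Math. J. 53 (2005), arXiv:math/0301313.

\bibitem[Zu]{Zu} S.~Zucker, Hodge theory with degenerating coefficients:
$L_2$ cohomology in the Poincar\'e metric, Ann. of Math. 109 (1979).

\end{thebibliography}
\end{document}
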